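# Sharp Separation Bounds and Minimax Rates for Finite Gaussian Mixtures in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nguyen, Le, Rinaldo and Ho bounded the Hellinger distance between Gaussian location mixtures from below by Wasserstein distances, with constants depending on the minimum separation $\Delta$ and the minimum weight. We find the optimal form of these bounds in every dimension. With at most $s$ components per cluster, the separation exponent is $2s-2$, and the weight enters through its square root or not at all. We then determine the minimax risk in every Wasserstein distance $W_r$, jointly in sample size, dimension, separation and weight, without logarithmic factors. The risk has a phase transition when the minimum weight is of order $\sqrt{d/n}$. Below it, components too light to be located slow down the estimation of the others by a fractional power of $d$. Finally, we give an estimator that adapts to the separation in high dimensions.

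## 1 Introduction

Let $X_1,\dots,X_n\in\mathbb R^d$ be independent with density
$$p_{G_*}(x)=\sum_{j=1}^{k_*}\pi_j^*\varphi(x-\theta_j^*),\qquad G_*=\sum_{j=1}^{k_*}\pi_j^*\delta_{\theta_j^*},$$
where $\varphi$ is the standard Gaussian density, $\|\theta_j^*\|\le R$ and $k_*\le k$. We study how the recovery of $G_*$ depends on the smallest distance $\Delta_{\rm sep}$ between atoms and on the smallest weight $\pi^*_{\min}$.

**From densities to parameters.** Rates for $G_*$ usually come from inequalities between the Hellinger distance $d_H$ and a Wasserstein distance $W_r$ [7, 8]. Nguyen, Le, Rinaldo and Ho [1] made their constants explicit in three regimes: one cluster, several clusters, and no structure. They deduced rates for the maximum likelihood estimator, such as $(d\log n/n)^{1/2}(\pi^*_{\min})^{-1}\Delta_{\rm sep}^{-(4k_*-3)}$ in the last regime.

**Earlier work on optimal rates.** On the line, Heinrich and Kahn [6] and Wu and Yang [5] found the minimax rate $n^{-1/(4k-2)}$ and faster rates for separated groups. The exponent $2k-2$ for two separated univariate measures is contained in the moment comparisons of [5]. Similar exponents occur in super-resolution [9] and for uniform weights [10].

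Doss, Wu, Yang and Zhou [4] proved that the worst-case $W_1$ rate in $\mathbb R^d$ is $(d/n)^{1/4}+n^{-1/(4k-2)}$. They left adaptation to separation open.

Two recent papers continue [1]. Paper [2] treats unknown covariances and obtains separation-dependent minimax rates in fixed dimension, with weights bounded below. Paper [3] gives upper bounds for sparse means. Neither determines how dimension, separation and weight interact.

**Goal and contributions.** We determine that interaction. Let $s$ be the largest cluster size, with $s=k_*$ if no structure is assumed.

- *Optimal Hellinger bounds* (Theorems 1–3). The table compares the coefficients in $d_H\gtrsim(\cdot)\,W$. The last column cannot be improved. Our bounds also become stronger when the atoms are far from collinear.

| | [1], clustered | [1], unstructured | This paper |
|---|---|---|---|
| Exact, local ($W_1$) | $\Delta_{\rm sep}^{2s-1}$ | $\Delta_{\rm sep}^{4k_*-3}$ | $\Delta_{\rm sep}^{2s-2}$ |
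| Exact, global ($W_1$) | $\pi^*_{\min}\Delta_{\rm sep}^{2s-1}$ | $\pi^*_{\min}\Delta_{\rm sep}^{4k_*-3}$ | $\sqrt{\pi^*_{\min}}\,\Delta_{\rm sep}^{2s-2}$ |
| Over-specified ($W_2^2$) | $\Delta_{\rm sep}^{2s-2}$ | $\Delta_{\rm sep}^{4k_*-3}$ | $\Delta_{\rm sep}^{2s-2}$ |

- *The minimax rate* (Theorem 4, the main result). Over mixtures with separation at least $\Delta$ and weights at least $w$, the $W_1$ risk is of order
$$\min\Big\{\frac{\sqrt{d/n}}{\Delta^{s-1}},\Big(\frac dn\Big)^{1/4}\Big\}+\min\Big\{\frac{\eta}{\Delta^{2s-2}},\,\eta^{1/(2s-1)}\Big\},\tag{1}$$
where
$$\eta=\begin{cases}n^{-1/2},&w\ge C\sqrt{d/n},\\ n^{-1/2}\,d^{(k-s)/(2k-1)},&w\le c\sqrt{d/n}.\end{cases}$$
- *Adaptation* (Theorem 5). One estimator, given only $k$ and $R$, attains (1) for all $s$ and $\Delta$ when the weights are bounded below. It answers the question of [4].

We borrow interpolation test functions from [1, 5], minimum distance fitting from [6, 11], and slicing and two-stage estimation from [4].

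## 2 Preliminaries

**Notation.** Let $\Theta$ be the closed ball of radius $R$ about the origin. Let $\mathcal G_k$ and $\mathcal E_k$ be the probability measures on $\Theta$ with at most, and exactly, $k$ atoms. Write $P_G$ for the law with density $p_G=G*\varphi$, and $d_H(G,G')^2=\frac12\int(\sqrt{p_G}-\sqrt{p_{G'}})^2$. Supremum norms of polynomials are taken on $\Theta$. Divided differences are written $[z_0,\dots,z_j]g$. Put
$$\tau=\sqrt{d/n},\qquad \varepsilon=n^{-1/2}.$$

**Assumptions.** We fix $k\ge2$, $R$, a macroscopic gap $D_0>0$ and an order $r\ge1$. Constants, including those in $\lesssim$ and $\asymp$, depend only on these. In minimax lower bounds and sharpness statements we assume $D_0\le 2^{-2k^3-2}R$, so that $\Theta$ has room for the clusters. A known covariance reduces to the identity by a linear change of variables.

**Definition 1.** A measure is *$s$-clustered* if every set of its atoms with diameter less than $D_0$ has at most $s$ elements. The class $\mathcal C(s,\Delta,w)$ consists of the $s$-clustered $G\in\mathcal G_k$ whose atoms are at least $\Delta$ apart and whose weights are at least $w$.

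The multi-cluster measures of [1] are $s_{\max}$-clustered. Every measure with $k_*$ atoms is $k_*$-clustered. For a single atom we set $\Delta_{\rm sep}=R$.

**Definition 2.** Let $G\in\mathcal G_k$ have atoms $\theta_j$. Its *interpolation constant* $\Lambda(G)$ is the infimum of $\max_j\|L_j\|_\infty$ over polynomials $L_j$ of degree at most $k$ such that
$$L_j(\theta_l)=\mathbf 1\{j=l\},\qquad \textstyle\sum_jL_j\equiv1 .$$
For $h\ge0$, let $\Gamma_h(G)=\max_j\prod_{l\ne j}(h\vee\|\theta_j-\theta_l\|)^{-1}$.

We always choose the $L_j$ within a factor two of the infimum. One admissible choice is $L_j=\prod_{l\ne j}\langle\theta-\theta_l,\theta_j-\theta_l\rangle/\|\theta_j-\theta_l\|^2$ for $j\ge2$, with $L_1=1-\sum_{j\ge2}L_j$. Hence, for $s$-clustered $G$ and $h\le R$,
$$\Lambda(G)\lesssim\Gamma_0(G),\qquad \Gamma_h(G)\lesssim(h\vee\Delta_{\rm sep})^{1-s}.\tag{2}$$

We work with a distance weaker than $d_H$:
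$$\rho(G,G')=\sup_{E\text{ half-space}}|P_G(E)-P_{G'}(E)|\le\sqrt2\,d_H(G,G').$$
Let $\Pi$ be the orthogonal projection onto a linear subspace $V$, and let $\Pi G$ be the image of $G$. Then $\rho(\Pi G,\Pi G')$ equals the same supremum for $G,G'$, restricted to half-spaces with normal in $V$. Indeed, $\langle e,\Pi\theta\rangle+N(0,1)$ is $\langle\Pi e,X\rangle$ plus independent noise. In particular, projection does not increase $\rho$.

**Lemma 1.** *Let $G,G'\in\mathcal G_k$.*

*(a) If $d=1$ and $g$ is a function on the union $S$ of the supports, then $|\int g\,d(G-G')|\lesssim\rho(G,G')\max|[z_0,\dots,z_j]g|$. The maximum is over $j\ge0$ and distinct points of $S$.*

*(b) In any dimension, $|\int P\,d(G-G')|\lesssim\|P\|_\infty\,\rho(G,G')$ for polynomials $P$ of degree at most $2k+2$.*

For measures $\mu,\mu'$ on the line, a *gap* is an interval $(a,a+\ell)$ between consecutive points of the union of their supports. Its *flux* is $q=|(\mu-\mu')(-\infty,a]|$.

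**Lemma 2.** *(a) For any $4k$ points of $\mathbb R^d$ there is a unit vector $e$ with $|\langle e,a-b\rangle|\gtrsim\|a-b\|$ for all pairs $a,b$ among them. Projection on $e$ changes Wasserstein distances between measures on these points by bounded factors only.*

*(b) For measures on the line with at most $k$ atoms each, $W_r^r(\mu,\mu')\asymp\max_{\rm gaps}\ell^rq$.*

## 3 Exact-specified Setting

The basic inequality is symmetric and does not involve the weights.

**Theorem 1.** *For all $G,G'\in\mathcal G_k$,*
$$W_1(G,G')\lesssim\Lambda(G)\Lambda(G')\,\rho(G,G').$$

**Theorem 2.** *Let $G_*\in\mathcal E_{k_*}$ be $s$-clustered.*

*(a) (Local bound) If $G\in\mathcal E_{k_*}$ and $\|\theta_j-\theta_j^*\|\le\Delta_{\rm sep}/4$ for every $j$, then*
$$d_H(G,G_*)\gtrsim\Delta_{\rm sep}^{2s-2}\,W_1(G,G_*).$$

*(b) (Global bound) For every $G\in\mathcal G_{k_*}$,*
$$d_H(G,G_*)\gtrsim\sqrt{\pi^*_{\min}}\,\Lambda(G_*)^{-2}\,W_1(G,G_*)\gtrsim\sqrt{\pi^*_{\min}}\,\Delta_{\rm sep}^{2s-2}\,W_1(G,G_*).$$

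*(c) (Sharpness) Let $2\le s\le k_*$. For every small $\Delta$, each bound is attained up to a constant by some $G\neq G_*$ with $\Delta_{\rm sep}=\Delta$. In (b) one can also require $\pi^*_{\min}\asymp w$, for any $w\in(0,1]$.*

**Remark 1.** The hypothesis of (a), one fitted atom near each true atom, is the one used in the local proofs of [1].

The constant $\Lambda$ detects geometry that pairwise distances miss. For a regular simplex of side $\Delta$, barycentric coordinates give $\Lambda\lesssim1/\Delta$. The exponent in (b) then drops to $2$, whatever $k_*$ is.

## 4 Over-specified Setting

**Theorem 3.** *Let $G_*\in\mathcal E_{k_*}$ be $s$-clustered. For every $G\in\mathcal G_k$,*
$$d_H(G,G_*)\gtrsim\Lambda(G_*)^{-2}\,W_2^2(G,G_*)\gtrsim\Delta_{\rm sep}^{2s-2}\,W_2^2(G,G_*).$$
*If $2\le s\le k_*<k$, this is attained up to a constant for every small $\Delta_{\rm sep}$.*

**Remark 2.** Theorems 2 and 3 apply to any estimator with a Hellinger guarantee. They therefore sharpen the maximum likelihood rates of [1] as in the table. They also show that the worst-case exponent without structure equals the single-cluster exponent.

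## 5 Minimax Rates

### 5.1 Known regime

Let $\mathcal R_r=\inf_{\hat G}\sup_{G_*\in\mathcal C(s,\Delta,w)}\mathbb E\,W_r(\hat G,G_*)$. Define
$$A_r=\sup_{w\le u\le1}u\,\min\Big\{1,\sqrt{\frac\tau u},\frac{\tau}{u\Delta^{s-1}}\Big\}^r,\qquad B_r(\eta)=\eta\,\big(\Delta\vee\eta^{1/(2s-1)}\big)^{-(2s-1-r)_+},$$
and $\bar\varepsilon=\varepsilon\,d^{(k-s)/(2k-1)}$. Note that $\varepsilon\le\bar\varepsilon\le\tau$.

**Theorem 4.** *There are constants $c,C>0$ such that, for all $n\ge2$, $d\le n$, $1\le s\le k$ and $0<\Delta,w\le c$,*
$$\mathcal R_r\asymp\begin{cases}\{A_r+B_r(\varepsilon)\}^{1/r},& w\ge C\tau,\\ \{A_r+B_r(\bar\varepsilon)\}^{1/r},& w\le c\tau.\end{cases}$$
*For $c\tau<w<C\tau$, the risk lies between these expressions up to constants. The same holds if the class is restricted to measures with exactly $k$ atoms.*

**Remark 3.** (i) For $r=1$ this is (1). For $r=2$ and $s\ge2$ it reads
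$$\mathcal R_2\asymp\min\Big\{\frac{\tau}{\sqrt w\,\Delta^{s-1}},\sqrt\tau\Big\}+\min\Big\{\frac{\sqrt\eta}{\Delta^{s-3/2}},\eta^{1/(2s-1)}\Big\},$$
with $\eta$ as in (1). Taking $s=k$ and $\Delta\to0$ in (1) recovers the rate of [4].

(ii) The factor $\sqrt d$ multiplies $\Delta^{-(s-1)}$, only half the exponent of the dimension-free term. A rate obtained by inserting a Hellinger error $\sqrt{d/n}$ into a linear inequality cannot show this.

(iii) With light components, the total number $k$ returns to the rate. For $k=3$ and $s=2$, the term $n^{-1/2}\Delta^{-2}$ becomes $d^{1/5}n^{-1/2}\Delta^{-2}$. This happens although the third component is at distance at least $D_0$ from the close pair.

### 5.2 Unknown regime

**Theorem 5.** *There is an estimator $\hat G$, depending only on $k$, $R$ and the data, with the following properties for $n\ge2$ and $d\le n$.*

*(a) Let $G_*\in\mathcal G_k$ and $\xi=\min\{\sqrt{\tau/\pi^*_{\min}},\ \tau\Lambda(G_*)/\pi^*_{\min}\}$. Then*
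$$\mathbb E\,W_1(\hat G,G_*)\lesssim\min\{\sqrt\tau,\tau\Lambda(G_*)\}+\inf_{0<h\le R}\{h+\varepsilon\,\Gamma_h(G_*)^2\}+\min\{\xi,\xi^2/\Delta_{\rm sep}\}.$$

*(b) Suppose that $k_0$ of the $k_*$ atoms have weights at least $\omega$ and mutual distances at least $\gamma$. Then*
$$\mathbb E\,W_1(\hat G,G_*)\le C_{\gamma,\omega}\big\{(d/n)^{1/4}+n^{-1/(4(k_*-k_0)+2)}\big\}.$$

**Remark 4.** By (2), for fixed $w$ part (a) attains (1) for all $s$ and $\Delta$ at once. For fixed $G_*$, the weights appear only in a term of order $d/n$. Part (b) extends the adaptive rates of [5, 6] to $\mathbb R^d$.

## 6 Proof Sketches

For Theorems 1–3, we join pairs of atoms by affine functions and combine these with products of Lagrange polynomials. Only two factors of $\Lambda$ appear.

For the upper bounds, half of the sample yields a subspace of dimension at most $k$. The other half estimates the projection of $G_*$ at noise level $\varepsilon$. Projecting costs $A_r$, and inverting the moments costs $B_r$.

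An atom of weight below $\tau$ may be missed by the subspace, and its projection may land at distance $t$ from a cluster. We can either ignore it or fit it. These options cost multiples of $\tau t^{2s-1}$ and $\varepsilon t^{2s-2k}$, which balance at $\bar\varepsilon$.

The matching lower bound hides $k-s$ light atoms in a random direction. The two resulting mixtures cannot be compared through a simple common null, because the direction is weakly recoverable. Lemma 8 compares them directly.

## 7 Discussion

Theorems 2–4 give the optimal dependence on separation and weight in all three regimes of [1]. Several finer questions remain:

- We locate the transition at $w\asymp\sqrt{d/n}$ only up to a constant factor.
- We do not prove that the adaptive estimator is minimax when the weights vanish.
- We do not claim that $\Lambda^{-2}$ is the best constant at each individual configuration.
- We have not optimized the dependence on $k$ or the running time.

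## Appendix A Proofs of the Upper Bounds

### A.1 Preliminary results

*Proof of Lemma 1.* (a) For a signed measure $\nu$ on at most $2k$ points of $[-R,R]$, write $m_\ell(\nu)=\int z^\ell d\nu$ and $M(\nu)=\max_{\ell<2k}|m_\ell(\nu)|$. Newton's interpolation formula gives
$$\Big|\int g\,d\nu\Big|\lesssim M(\nu)\max|[z_0,\dots,z_j]g|.$$
In particular, $|m_\ell(\nu)|\lesssim(1+R)^\ell M(\nu)$ for all $\ell$.

It remains to show $M(\nu)\lesssim\sup|\nu*\Phi|$, where $\Phi$ is the normal distribution function. If not, there are $\nu_i$ with $M(\nu_i)=1$ and $\nu_i*\Phi\to0$ uniformly. Along a subsequence, $m_\ell(\nu_i)\to m_\ell$ for every $\ell$. Since $\sup|\Phi^{(\ell)}|\le C^\ell\sqrt{\ell!}$, Taylor expansion and dominated convergence give $\sum_\ell(-1)^\ell m_\ell\Phi^{(\ell)}/\ell!\equiv0$.

Differentiate and divide by $\varphi$. The Hermite series $\sum m_\ell{\rm He}_\ell/\ell!$ then vanishes, and it converges in $L^2(\varphi)$. So every $m_\ell$ is zero, contradicting $M(\nu_i)=1$.

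(b) Restrict $P$ to the span of the atoms, which has dimension at most $2k$. There, polynomials of degree at most $2k+2$ have a fixed basis of functions $\langle e,\theta\rangle^\ell$ with $\|e\|=1$. By equivalence of norms, the coefficients of $P$ are $O(\|P\|_\infty)$. Apply (a) in each direction $e$. ∎

*Proof of Lemma 2.* (a) Draw $e$ uniformly from the unit sphere of the span of the points, and take a union bound over pairs. The projection is then bi-Lipschitz on the points, so couplings can be lifted.

(b) Every coupling carries mass at least $q$ across a gap, and the monotone coupling carries exactly $q$. There are fewer than $2k$ gaps, so $(\sum\ell)^r\le(2k)^{r-1}\sum\ell^r$. ∎

### A.2 Proofs of the inequalities in Theorems 1–3

*Theorem 1.* Let $f$ be 1-Lipschitz with $f(0)=0$. For atoms $\theta_i$ of $G$ and $\theta'_j$ of $G'$, take an affine $a_{ij}$ of slope at most one that equals $f$ at both points. Then $\|a_{ij}\|_\infty\le3R$. Put
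$$P=\sum_{i,j}L_iL'_j\,a_{ij}.$$
We have $P(\theta_i)=\sum_jL'_j(\theta_i)f(\theta_i)=f(\theta_i)$, and likewise $P(\theta'_j)=f(\theta'_j)$. Also $\|P\|_\infty\lesssim\Lambda(G)\Lambda(G')$. Lemma 1(b) and Kantorovich–Rubinstein duality finish the proof. ∎

*Theorem 3.* Write $\Lambda=\Lambda(G_*)$ and $\rho=\rho(G,G_*)$. Let $L_i$ be the polynomials of $G_*$, and put
$$\lambda_i(\theta)=\|\theta-\theta_i^*\|,\qquad Q=\sum_iL_i^2\lambda_i^2 .$$
Since $Q$ vanishes on the true atoms, Lemma 1(b) gives $\int Q\,dG\lesssim\Lambda^2\rho$.

Let $\bar G$ be obtained by sending each atom of $G$ to a nearest true atom. As $\sum L_i^2\ge1/k$, we have $\min_i\lambda_i^2\le kQ$. Thus $W_2^2(G,\bar G)\lesssim\Lambda^2\rho$.

On the true atoms, squared distance is within a factor $k$ of the shortest-path metric that it generates. Duality for that metric gives values $\psi_i$ with $\psi_1=0$ and $|\psi_i-\psi_l|\le\|\theta_i^*-\theta_l^*\|^2$, such that
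$$W_2^2(\bar G,G_*)\le k\int\psi\,d(\bar G-G_*).$$
Take affine $a_{il}$, of slope at most $\|\theta_i^*-\theta_l^*\|$, equal to $\psi_i$ at $\theta^*_i$ and $\psi_l$ at $\theta^*_l$. Set $P=\sum_{i,l}L_iL_la_{il}$. Then $P(\theta_i^*)=\psi_i$ and $\|P\|_\infty\lesssim\Lambda^2$.

If $\theta_j^*$ is nearest to $\theta$ and $\lambda_i\le\lambda_l$, then
$$|a_{il}(\theta)-\psi_j|\le(\lambda_i+\lambda_l)\lambda_i+(\lambda_i+\lambda_j)^2\le6\lambda_i\lambda_l .$$
The case $\lambda_l\le\lambda_i$ is symmetric. Hence $|P(\theta)-\psi_j|\le6(\sum_i|L_i|\lambda_i)^2\le6kQ(\theta)$, and
$$\int\psi\,d(\bar G-G_*)\le\int P\,d(G-G_*)+6k\int Q\,dG\lesssim\Lambda^2\rho .$$
So $W_2^2(G,G_*)\lesssim\Lambda^2\rho$. Now use (2). ∎

*Theorem 2.* In (a), $\Gamma_0(G)\le2^k\Gamma_0(G_*)$, so Theorem 1 and (2) apply.

For (b), keep the preceding notation and let $c$ be small. If $\Lambda^2\rho\ge c\pi^*_{\min}$, then
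$$W_1\le W_2\lesssim(\Lambda^2\rho)^{1/2}\lesssim\Lambda^2\rho/\sqrt{\pi^*_{\min}}.$$

Otherwise, consider the matrix $M=(\int L_jL_l\,dG)_{j,l}$. By Lemma 1(b), it is within $O(\Lambda^2\rho)$ of ${\rm diag}(\pi^*)$, so $M\succeq\frac12\pi^*_{\min}I$. Also $M=N^\top{\rm diag}(\pi)N\preceq N^\top N$, where $N_{ij}=L_j(\theta_i)$. Therefore $N$ is square and $\|N^{-1}\|\le\sqrt{2/\pi^*_{\min}}$.

The polynomials $L'_i=\sum_j(N^{-1})_{ji}L_j$ satisfy $L_i'(\theta_l)=\mathbf 1\{i=l\}$. They sum to one because $N\mathbf 1=\mathbf 1$. Thus $\Lambda(G)\lesssim\Lambda/\sqrt{\pi^*_{\min}}$, and Theorem 1 applies. ∎

### A.3 The first stage

Split the sample into halves with empirical laws $\hat P_1,\hat P_2$. Let $\tilde G\in\mathcal G_k$ minimize $\sup_E|P_G(E)-\hat P_1(E)|$ over half-spaces, to within $\varepsilon$. Let $V$ be the linear span of its atoms and $\Pi$ the projection onto $V$. Define
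$$\hat\rho(G)=\sup\{|P_G(E)-\hat P_2(E)|:\ E\text{ a half-space with normal in }V\}.$$
Here and below, approximate minimizers are selected measurably from countable dense families.

We use the following standard fact [11]. For $m$ observations and a class of sets of VC dimension $p$, the uniform deviation is at most $(C\sqrt p+x)/\sqrt m$ with probability at least $1-e^{-2x^2}$.

Since $\Pi\tilde G=\tilde G$, we have $\rho(G_*,\Pi G_*)\le2\rho(G_*,\tilde G)$. Also $\dim V\le k$, and $V$ is independent of $\hat P_2$. So there are a constant $C_1$ and a random variable $Z\ge1$, each of whose moments is bounded by a constant, such that
$$\rho(G_*,\Pi G_*)\le C_1\tau+Z\varepsilon,\qquad\hat\rho(G_*)\le Z\varepsilon.\tag{3}$$

**Lemma 3.** *For $G\in\mathcal G_k$ and any orthogonal projection $\Pi$, the displacements $\xi_j=\|\theta_j-\Pi\theta_j\|$ satisfy*
$$\pi_j\xi_j^2\lesssim\rho(G,\Pi G),\qquad\pi_j\xi_j\lesssim\Lambda(G)\rho(G,\Pi G).$$

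*Proof.* Apply Lemma 1(b) to $\|\theta-\Pi\theta\|^2$ and to $L_j(\theta)\langle e,\theta-\Pi\theta\rangle$, where $e$ is the unit vector along $\theta_j-\Pi\theta_j$. Both polynomials vanish on the range of $\Pi$. ∎

### A.4 Test functions

Let $S\subset[-R,R]$ have at most $4k$ points. An *$h$-block* is a maximal run of points whose consecutive distances are less than $h$. Call $g:S\to\mathbb R$ *$h$-smooth* if $|[z_0,\dots,z_j]g|\le h^{1-j}$ for all $j\ge1$ and all distinct points.

**Lemma 4.** *If $g$ is 1-Lipschitz on $S$ and $h$-smooth on each $h$-block, then $2^{-4k}g$ is $h$-smooth on $S$.*

*Proof.* We show $|[z_0,\dots,z_j]g|\le2^{j-1}h^{1-j}$ for $z_0<\dots<z_j$, by induction on $j$. This holds if $j=1$ or if the points lie in one block. Otherwise $z_j-z_0\ge h$, and the recursion for divided differences applies. ∎

**Lemma 5.** *Let $\mu,\mu'\in\mathcal G_k$ be measures on the line. Put $\nu=\mu-\mu'$ and let $S$ be the union of their supports. Let $0<h\le t\le1$. Suppose that $Y\subset S$ has at most $2s$ points in each $t$-block of $S$. Then every $h$-smooth $g$ satisfies*
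$$\Big|\int g\,d\nu\Big|\lesssim(t/h)^{2s-2}\big\{t\,|\nu|(S\setminus Y)+t^{2-2k}\rho(\mu,\mu')\big\}.$$

*Proof.* Put $M=(t/h)^{2s-2}$. On each $t$-block, let $\tilde g$ be the Lagrange interpolant of $g$ at the points of $Y$ in that block. If there are none, interpolate at one arbitrary point of the block.

A block has length at most $2kt$. By Newton's formula, on its convex hull
$$|\tilde g^{(j)}|\lesssim\sum_{i=j}^{2s-1}h^{1-i}t^{i-j}\lesssim Mt^{1-j}\qquad(j\ge1).$$
Thus $\tilde g=g$ on $Y$ and $|\tilde g-g|\lesssim Mt$ on $S$. Different blocks are at least $t$ apart, so $\tilde g$ is $O(M)$-Lipschitz on $S$.

By Lemma 4, $\tilde g/(CM)$ is $t$-smooth. Subtract a constant from $\tilde g$ and apply Lemma 1(a). This gives $|\int\tilde g\,d\nu|\lesssim Mt^{2-2k}\rho(\mu,\mu')$. The remainder $g-\tilde g$ contributes $O(Mt\,|\nu|(S\setminus Y))$. ∎

### A.5 Upper bound in Theorem 4

**Proposition 1.** *Let $G,G'\in\mathcal C(s,\Delta,w)$, let $\Pi$ be an orthogonal projection, and let $z\ge1$. Suppose that*
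$$\rho(G,\Pi G)\le z\tau,\qquad\rho(G',\Pi G')\le z\tau,\qquad\rho(\Pi G,\Pi G')\le z\varepsilon .$$
*Then $W_r^r(G,G')\lesssim z^r\{A_r+B_r(\eta)\}$ with $\eta=\bar\varepsilon$. If $\Pi$ moves every atom by less than $D_0/4$, one may take $\eta=\varepsilon$.*

*Proof. Step 1 – Projection.* Put $H=\Pi G$ and $H'=\Pi G'$. Let $T$ be the sum of $\pi_j\xi_j^r$ over the atoms of both measures. Lemma 3, (2) and $\xi_j\le R$ give $T\lesssim z^rA_r$. It remains to bound $W_r^r(H,H')$.

Obtain $F$ from $G$ by projecting only the atoms with $\xi_j<\Delta/4$, and obtain $F'$ likewise. The atoms of each are at least $\Delta/2$ apart, and
$$\Delta^{r-1}\{W_1(F,H)+W_1(F',H')\}\lesssim T.\tag{4}$$

Let $S$ be the union of the supports of $H$ and $H'$. Let $Y\subset S$ consist of the images of atoms with $\xi_j<D_0/4$. A set of diameter less than $D_0/2$ contains at most $2s$ points of $Y$. With $\nu=H-H'$, Lemma 3 gives $|\nu|(S\setminus Y)\lesssim z\tau$.

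Apply Lemma 2(a) to the supports of $H,H',F,F'$. We may then assume that all four measures lie on the line, with distances changed by bounded factors.

*Step 2 – Smooth test functions.* For a small constant $t_0\le1$ and any $t\le t_0$, each $t$-block of $S$ contains at most $2s$ points of $Y$. We claim that for $0<h\le2R$ and $h$-smooth $g$,
$$\Big|\int g\,d\nu\Big|\lesssim z\eta\,h^{2-2s}.\tag{5}$$
Take $t=t_0d^{-1/(4k-2)}$, so that $\tau t^{2s-1}\asymp\varepsilon t^{2s-2k}\asymp\bar\varepsilon$. Under the additional hypothesis, $Y=S$, and we take $t=t_0$ instead.

For $h\le t$, (5) is Lemma 5. For $h>t$, subtract a constant from $g$ and use Lemma 1(a). This bounds the integral by a multiple of $z\varepsilon h^{2-2k}\le z\varepsilon t^{2s-2k}h^{2-2s}$.

*Step 3 – Long gaps.* Consider a gap $(a,a+\ell)$ of $H,H'$ with flux $q\le1$. By Lemma 4, a constant multiple of $\ell\,\mathbf 1_{(-\infty,a]}$ is $\ell$-smooth on $S$. So (5) gives
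$$\ell^rq\lesssim z\min\{\ell^r,\eta\ell^{r+1-2s}\}.$$
For $\Delta\le\ell\le2R$, this minimum is $O(B_r(\eta))$.

*Step 4 – Short gaps.* If $\ell<\Delta$, then $\ell^rq\le\min\{\Delta^r,\Delta^{r-1}W_1(H,H')\}$.

Let $f$ be 1-Lipschitz with $W_1(F,F')=\int f\,d(F-F')$. Choose $h=c\Delta$ so small that each $h$-block of the union of the four supports contains at most one atom of $F$ and at most one of $F'$. On each block, let $g$ be the Lagrange interpolant of $f$ at these atoms, or at one arbitrary point if there are none.

Then $g$ is affine on blocks with slope at most one, and $|g-f|\lesssim h$. Hence $g$ is $O(1)$-Lipschitz, and a constant multiple of it is $h$-smooth. Since $g=f$ on the atoms of $F$ and $F'$, (5) gives
$$W_1(F,F')\lesssim z\eta\Delta^{2-2s}+W_1(F,H)+W_1(F',H').$$
With (4), we obtain $\ell^rq\lesssim z\min\{\Delta^r,\eta\Delta^{r+1-2s}\}+T\lesssim zB_r(\eta)+T$. Lemma 2(b) completes the proof. ∎

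Now let $\hat G\in\mathcal C(s,\Delta,w)$ minimize
$$(\rho(G,\Pi G)-C_1\tau)_++\hat\rho(G)$$
to within $\varepsilon$. By (3), its value is at most $3Z\varepsilon$. Therefore
$$\rho(\hat G,\Pi\hat G)\le C_1\tau+3Z\varepsilon,\qquad\rho(\Pi\hat G,\Pi G_*)\le4Z\varepsilon.$$
Proposition 1 with $z=C_1+4Z$ gives the upper bound with $\bar\varepsilon$, for every $w$.

Suppose that $w\ge C\tau$ with $C$ large. If $Z\le\sqrt d$, Lemma 3 shows that all atoms of $\hat G$ and $G_*$ move by less than $D_0/4$, so $\eta=\varepsilon$ is allowed. If $Z>\sqrt d$, then $B_r(\bar\varepsilon)\le(\bar\varepsilon/\varepsilon)B_r(\varepsilon)\le ZB_r(\varepsilon)$. In both cases
$$W_r^r(\hat G,G_*)\lesssim Z^{r+1}\{A_r+B_r(\varepsilon)\}.$$
Take $r$-th roots and expectations. ∎

### A.6 Proof of Theorem 5

The next lemma adapts an interpolation argument of [5].

**Lemma 6.** *For $G,G'\in\mathcal G_k$ and $h,h'>0$,*
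$$W_1(G,G')\lesssim h+h'+\Gamma_h(G)\Gamma_{h'}(G')\,\rho(G,G').$$

*Proof.* By Lemma 2, it suffices to work on the line and bound $\ell q$ for a gap with $\ell\ge h\vee h'$. Let $x$ be its midpoint.

For distinct points at distances $\lambda_0\le\dots\le\lambda_j$ from $x$, the divided difference of $\mathbf 1_{(-\infty,x)}$ is at most $2^j/(\lambda_1\cdots\lambda_j)$ in absolute value. This follows by induction. For $j\ge1$, the difference vanishes if all points lie on one side of $x$. Otherwise, the extreme points are at least $\lambda_j$ apart.

All distances are at most $2R$, and the smallest is $\ell/2$. Lemma 1(a) therefore gives
$$\ell q\lesssim\rho(G,G')\cdot\frac{\ell}{\prod_i|\theta_i-x|}\cdot\frac{\ell}{\prod_j|\theta'_j-x|}.$$
If $\theta_i$ is the atom of $G$ nearest to $x$, then $|\theta_l-x|\ge\frac12(\ell\vee|\theta_l-\theta_i|)$ for every $l$. So the first fraction is $O(\Gamma_h(G))$. Likewise, the second is $O(\Gamma_{h'}(G'))$. ∎

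Let $(\hat G,\hat h)$ minimize, within a factor two,
$$J(G,h)=h+\varepsilon\,\Gamma_h(G)^2\,(1+\hat\rho(G)/\varepsilon)^2$$
over $0<h\le R$ and $G\in\mathcal G_k$ supported on $V$. Put $H=\Pi G_*$, and note that $\hat\rho(H)=\hat\rho(G_*)$. We have
$$\rho(\hat G,H)\le\hat\rho(\hat G)+\hat\rho(H)\le\varepsilon(1+\hat\rho(\hat G)/\varepsilon)(1+\hat\rho(H)/\varepsilon).$$
Lemma 6 and the inequality $2ab\le a^2+b^2$ give, for every $h\in(0,R]$,
$$W_1(\hat G,H)\lesssim J(\hat G,\hat h)+J(H,h)\lesssim h+Z^2\varepsilon\,\Gamma_h(H)^2.\tag{6}$$
By (3) and Lemma 3, $W_1(G_*,H)\lesssim Z\min\{\sqrt\tau,\tau\Lambda(G_*)\}$. Also, the largest displacement $\bar\xi$ is $O(Z\xi)$.

(a) If $\bar\xi\le\Delta_{\rm sep}/4$, then $\Gamma_h(H)\lesssim\Gamma_h(G_*)$. Otherwise, $\Gamma_{h\vee\bar\xi}(H)\lesssim\Gamma_h(G_*)$ and $\bar\xi\le4\bar\xi^2/\Delta_{\rm sep}$. Apply (6) at $h$ or at $h\vee\bar\xi$, respectively, and take expectations.

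(b) Constants here also depend on $\gamma,\omega$. If $Z\tau$ exceeds a small constant, the loss is at most $2R\lesssim\sqrt{Z\tau}$.

Otherwise, Lemma 3 shows that the $k_0$ heavy atoms stay $\gamma/2$ apart under $\Pi$. Every point is then at distance at least $\gamma/4$ from $k_0-1$ of their images. Thus $\Gamma_h(H)\lesssim h^{-(k_*-k_0)}$. Take $h=R\varepsilon^{1/(2(k_*-k_0)+1)}$ in (6). ∎

## Appendix B Proofs of the Lower Bounds

We use the two-point method, its version for two priors, and Fano's inequality in their usual forms [12]. Throughout, $a>0$ is a small constant chosen last, before the constant $c$ of Theorem 4. Constants implied in intermediate estimates do not depend on $a$.

### B.1 Constructions

For a boundedly supported signed measure $\sigma$, put
$$\|\sigma\|_\varphi^2=\int\frac{(\sigma*\varphi)^2}{\varphi}=\iint e^{\langle\theta,\theta'\rangle}\,d\sigma\,d\sigma .$$
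On the line, this equals $\sum_\ell m_\ell(\sigma)^2/\ell!$. For a centred probability measure on the ball of radius $2R$, Jensen's inequality gives $p_\mu\ge e^{-2R^2}\varphi$. Divergences are invariant under a common translation, so we centre our measures when computing them.

**Alternating pairs.** For distinct nodes, let
$$D[z_1,\dots,z_N]=\sum_i\frac{\delta_{z_i}}{\prod_{l\ne i}(z_i-z_l)}.$$
Integration against $D$ is the divided difference at the nodes. If $|z_i|\le T$, its moments satisfy
$$m_\ell=0\ \ (\ell<N-1),\qquad m_{N-1}=1,\qquad|m_\ell|\le\tbinom{\ell}{N-1}T^{\ell-N+1}.\tag{7}$$
For $N\ge3$, choose $\beta>0$ so that $\beta D=\mu-\mu'$, with $\mu,\mu'$ mutually singular probability measures. They sit on alternate nodes and have the same mean. By (7),
$$d_H(\mu,\mu')\lesssim\|\mu-\mu'\|_\varphi\lesssim\beta.\tag{8}$$

If a pair on $[0,D_0]$ has too few atoms, we *pad* it. That is, we halve both measures and spread the remaining mass equally over common atoms at $2D_0,4D_0,\dots$. This halves the fluxes and does not increase $d_H$.

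**Lemma 7.** *Let $s\ge2$, $0\le m\le k-s$, $0<b\le h/2$ and $t\ge2sh$. Take the inner nodes $jh$ and $jh+b$ for $1\le j\le s$, and the outer nodes $2^{ki}t$ for $1\le i\le2m$. Then:*

- *$\beta\asymp bh^{2s-2}t^{2m}$;*
- *the inner weights are $\asymp1$, and the outer weights are $\asymp bh^{2s-2}t^{1-2s}$;*
- *$W_r^r(\mu,\mu')\gtrsim bh^{r-1}$, and the same holds after padding when $m=0$.*

*Proof.* The masses of $|D|$ are $\asymp(bh^{2s-2}t^{2m})^{-1}$ at inner nodes and $\asymp t^{1-2s-2m}$ at outer nodes. The former dominate, which gives the first two claims.

Order the nodes increasingly and put $\Omega(x)=\prod_{l\ge3}(x-z_l)$. The flux of the gap $(h+b,2h)$ is $\beta|[z_1,z_2](1/\Omega)|$. For some $x\in(z_1,z_2)$, it equals
$$\frac{\beta}{|\Omega(x)|}\sum_{l\ge3}\frac1{z_l-x}\gtrsim\frac{\beta}{h^{2s-1}t^{2m}}\asymp\frac bh.$$
This gap has length at least $h/2$. Apply Lemma 2(b). ∎

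**Lifts.** Let $f$ be a function with $|f|\le R$ on the atoms in question. For a signed measure $\sigma$ on the line and $v\in\mathbb R^{d-1}$, let $\sigma^v$ be its image under $x\mapsto(x,f(x)v)$. For unit vectors with $\zeta=\langle v,v'\rangle$, expanding the exponential gives
$$\langle\sigma^v,\sigma^{v'}\rangle_\varphi=\sum_{\ell\ge0}\frac{\zeta^\ell}{\ell!}\|f^\ell\sigma\|_\varphi^2.\tag{9}$$
For a centred probability measure $\mu$, integrating out the last $d-1$ coordinates gives
$$\int\frac{p_{\mu^v}p_{\mu^{v'}}}{p_{\mu^0}}=1+\sum_{\ell\ge1}\frac{\zeta^\ell}{\ell!}\int\frac{((f^\ell\mu)*\varphi)^2}{\mu*\varphi}\le1+C\Big\{|\zeta|\,\|f\mu\|_\varphi^2+\zeta^2\Big(\int f^2d\mu\Big)^2\Big\}.\tag{10}$$

### B.2 Sharpness in Theorems 2 and 3

Each pair below is padded so that $G_*$ has $k_*$ atoms. Its cluster consists of $\Delta,2\Delta,\dots,s\Delta$. Hellinger distances are bounded by (8).

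*Local bound.* Use Lemma 7 with $m=0$, $h=\Delta$ and $b=\Delta/4$. Then $d_H\lesssim\Delta^{2s-1}$ and $W_1\gtrsim\Delta$.

*Global bound.* Put $y=\sqrt w/2$. Take $\Delta$ times the following $2s$ nodes:
$$1-y,\ 1,\ 1+y;\qquad j,\ j+y^2\quad(2\le j<s);\qquad s.$$
The masses of $|D|$ are $\asymp y^{-2}\Delta^{1-2s}$, except at the last node, where the mass is $\asymp\Delta^{1-2s}$. Thus $\pi^*_{\min}\asymp y^2$ and $d_H\lesssim y^2\Delta^{2s-1}$. The fitted atom at $(1-y)\Delta$ has weight $\asymp1$, so $W_1\gtrsim y\Delta$.

*Over-specified bound.* Take the nodes $i\Delta/2$ for $1\le i\le2s+1$. The fitted measure has one extra atom, $d_H\lesssim\Delta^{2s}$ and $W_2^2\gtrsim\Delta^2$. ∎

### B.3 The terms $B_r(\varepsilon)$ and $A_r$

*The term $B_r(\varepsilon)$.* If $r\ge2s-1$, start from equal weights at $2D_0,\dots,2kD_0$. Move mass $a\varepsilon$ between two atoms. Then $d_H\lesssim a\varepsilon$ and $W_r^r\gtrsim a\varepsilon=aB_r(\varepsilon)$.

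If $r<2s-1$, then $s\ge2$. Use Lemma 7 with padding and
$$m=0,\qquad h=\Delta\vee c_1\varepsilon^{1/(2s-1)},\qquad b=a\varepsilon h^{2-2s}.$$
Here $c_1$ is small enough that the nodes lie in $[0,D_0]$. Both measures belong to the class. Moreover, $d_H\lesssim a\varepsilon$ and $W_r^r\gtrsim aB_r(\varepsilon)$.

In either case, the two-point method gives $\mathcal R_r^r\gtrsim B_r(\varepsilon)$.

*The term $A_r$.* Fix $u\in[w,1]$ and put $\xi=\min\{1,\sqrt{\tau/u},\tau/(u\Delta^{s-1})\}$. We show $\mathcal R_r^r\gtrsim u\xi^r$. Let $d_0$ be a large constant.

Suppose first that $d<d_0$, so that $\tau\asymp\varepsilon$. If $s=1$ or $r\ge2$, then $u\xi^r\lesssim\varepsilon\lesssim B_r(\varepsilon)$. Otherwise $u\xi^r=(u\xi)^{2-r}(u\xi^2)^{r-1}$, and
$$u\xi^r\lesssim\min\{\varepsilon\Delta^{-(s-1)(2-r)},\varepsilon^{r/2}\}\le B_r(\varepsilon).$$

Now let $d\ge d_0$. At the cost of a factor $k$, assume $u\le1/k$. Let $\mu$ have atoms $\Delta,\dots,s\Delta$ and $k-s$ further atoms at $2D_0,4D_0,\dots$. Give the first atom weight $u$ and the others equal weights. Define $f$ on the atoms by
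$$f\mu=au\xi\Delta^{s-1}D[\Delta,\dots,s\Delta].$$
Then $|f|\lesssim a\xi$ and $|f(\Delta)|\asymp a\xi$. Also $\|f\mu\|_\varphi\lesssim a\tau$ and $\int f^2d\mu\lesssim a^2\tau$.

Every lift $\mu^v$ with $\|v\|=1$ lies in the class. By (10) with $v'=v$, the $n$-sample Kullback–Leibler divergence of $\mu^v$ from $\mu^0$ is $O(a^2d)$.

Choose $e^{c_2d}$ unit vectors with pairwise inner products at most $1/2$ in absolute value. For two of them, the first atom of $\mu^v$ is at distance $\gtrsim a\xi$ from the plane supporting $\mu^{v'}$. Hence $W_r^r(\mu^v,\mu^{v'})\gtrsim a^ru\xi^r$. Fano's inequality gives the claim. ∎

### B.4 Comparing two mixtures of product laws

**Lemma 8.** *Let $v$ be random. Let $p_v^0,p_v^1\ge c_0\varphi$ be densities, uniformly bounded in the norm $\|g\|^2=\int g^2/\varphi$. Put $g_v=p_v^1-p_v^0$ and $p_v^\alpha=p_v^0+\alpha g_v$. Under $\mathbb E_\alpha$, let the observations be i.i.d. with density $p_v^\alpha$ given $v$. Let $Q^\alpha$ be the marginal law of the first $n$ observations. Then*
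$${\rm TV}(Q^0,Q^1)^2\le\frac{Cn}{c_0}\sup_{0\le\alpha\le1}\mathbb E_\alpha\big\|\mathbb E_\alpha[g_v\mid X_1,\dots,X_{2n}]\big\|^2 .$$

*Proof.* Let $I_N(\alpha)$ be the Fisher information about $\alpha$ in $N$ observations, with $v$ integrated out. It is nondecreasing in $N$. By Cauchy–Schwarz, ${\rm TV}(Q^0,Q^1)\le\frac12\int_0^1\sqrt{I_n(\alpha)}\,d\alpha$.

Fix $\alpha$. The posterior means $\mathbb E[g_v\mid X_1,\dots,X_j]$ form a Hilbert-space martingale. Let $e_j$ be their mean squared norms, so the increments have mean squared norm $e_j-e_{j-1}$. Choose $N$ with $n<N-1\le2n$ and
$$e_{N-1}-e_{N-2}\le e_{2n}/n.$$

Among the first $N$ observations, let $M_{-i}$ be the posterior mean of $g_v$ given all but $X_i$. Define $M_{-ij}$ similarly, omitting two observations. Put
$$U_i=M_{-i}(X_i)/p_v^\alpha(X_i).$$
If $q$ denotes marginal densities, then $\partial_\alpha q(x)=\sum_iq(x_{-i})M_{-i}(x_i)$. Thus the score equals $\mathbb E[\sum_iU_i\mid X_1,\dots,X_N]$, and $I_N\le\mathbb E(\sum_iU_i)^2$.

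Given $v$, take the Hoeffding decomposition [14] $U_i=\sum_KU_{i,K}$ over $K\subset\{1,\dots,N\}$. Since $\int M_{-i}=0$, only sets containing $i$ occur. Orthogonality and Cauchy–Schwarz give
$$\mathbb E\Big(\sum_iU_i\Big)^2\le\sum_K|K|\sum_{i\in K}\mathbb EU_{i,K}^2=\sum_{i,j}\sum_{K\ni i,j}\mathbb EU_{i,K}^2.$$

For $j=i$, the inner sum is $\mathbb EU_i^2\le e_{N-1}/c_0$. For $j\ne i$, it is at most $\mathbb E(U_i-U')^2$ for any $U'$ not depending on $X_j$. The choice $U'=M_{-ij}(X_i)/p_v^\alpha(X_i)$ bounds it by $(e_{N-1}-e_{N-2})/c_0$. Summing gives $I_n\le I_N\le Cne_{2n}/c_0$. ∎

### B.5 The term $B_r(\bar\varepsilon)$

Assume $w\le c\tau$ and put
$$m=k-s,\qquad t=d^{-1/(4k-2)},\qquad h=\Delta\vee\bar\varepsilon^{1/(2s-1)}.$$
Then $\varepsilon=\tau t^{2k-1}$ and $\bar\varepsilon=\varepsilon t^{-2m}=\tau t^{2s-1}$.

*Step 1 – Reductions.* If $m=0$ or $d<d_0$, then $\bar\varepsilon\asymp\varepsilon$ and Section B.3 applies. Taking $u=\tau$ shows $A_r\ge\tau$. This settles $r\ge2s-1$, where $B_r(\bar\varepsilon)=\bar\varepsilon\le\tau$. For $r<2s-1$,
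$$B_r(\bar\varepsilon)=\tau(t/h)^{2s-1}h^r,$$
which is $O(\tau)$ if $h\ge c_3t$. We may therefore assume $m\ge1$, $d\ge d_0$, $r<2s-1$ and $h\le c_3t$, with $c_3$ small.

*Step 2 – The pair.* Apply Lemma 7 with $b=a\bar\varepsilon h^{2-2s}\le ah$. For $d_0$ large, all nodes lie in $[0,R/2]$. The measures $\mu,\mu'$ have $k$ atoms each, and
$$\beta\asymp a\varepsilon,\qquad\text{outer weights}\asymp a\tau,\qquad W_r^r(\mu,\mu')\gtrsim aB_r(\bar\varepsilon).$$
All weights are at least $w$ once $c$ is small relative to $a$.

Let $N_\mu,N_{\mu'}$ be the monic polynomials of degree $k$ vanishing on the respective supports. Lift both measures by
$$f=\kappa R\,t^{-k}(N_\mu-N_{\mu'}),\qquad\kappa=2^{-2k^3-1}.$$
This polynomial has degree at most $k-1$. On the nodes, $|f|\le R/2$. On the inner nodes,
$$|f|\lesssim bh^{s-1}t^{-s},\tag{11}$$
so $|f|\le\kappa R/2$ there when $c_3$ is small.

At an outer atom $z$ of $\mu$, the value $|N_{\mu'}(z)|$ lies between $2^{-k}$ and $1$ times $\prod_{y\in{\rm supp}\,\mu'}(z\vee y)$. This product is at least $(2^kt)^k$. It grows by a factor of at least $2^{2k}$ from one outer atom of $\mu$ to the next. So $|f|\ge\kappa R$ at the outer atoms, and $|f|$ at least doubles from each to the next. The same holds for $\mu'$.

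Each lifted outer atom is thus at distance at least $\kappa R/2\ge D_0$ from all other atoms of its measure. Consequently, $\mu^v$ and $\mu'^v$ belong to $\mathcal C(s,\Delta,w)$ for every unit $v$.

*Step 3 – Moments of the lifts.* Put $\nu=\mu-\mu'$ and $\sigma=\kappa R\beta t^{-k}\asymp a\tau t^{k-1}$. Factoring the denominators in $\nu=\beta D$ gives
$$f\mu=-\sigma D[{\rm supp}\,\mu],\qquad f\mu'=-\sigma D[{\rm supp}\,\mu'].$$
Hence $\int f\,d\mu=\int f\,d\mu'=0$, and all lifts have the same mean. After centring, all nodes are $O(t)$.

By (11), the inner nodes contribute $O(b^2h^{2s-2}t^{-2s})=O(a\tau b/t)$ to $\int f^2d(\mu+\mu')$. The outer nodes contribute $O(a\tau)$. Also $\int f^2d\nu=0$, because $\deg f^2\le2k-2$.

Together with (7), these facts give, for $\mu_\alpha=(1-\alpha)\mu+\alpha\mu'$,
$$\|f\mu_\alpha\|_\varphi\lesssim a\tau t^{k-1},\qquad\int f^2d\mu_\alpha\lesssim a\tau,\tag{12}$$
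$$\|\nu\|_\varphi\lesssim a\varepsilon,\quad\|f\nu\|_\varphi\lesssim a\tau t^k,\quad\|f^2\nu\|_\varphi\lesssim a\tau t,\quad\|f^\ell\nu\|_\varphi\lesssim R^\ell a\tau\ \ (\ell\ge3).\tag{13}$$

*Step 4 – Posterior overlap.* This step is a second-moment argument of the kind used for spiked models [13]. Let $v$ be uniform on the unit sphere of $\mathbb R^{d-1}$. Draw $2n$ observations from $p_{\mu_\alpha^v}$, let $v'$ be a posterior sample, and put $\zeta=\langle v,v'\rangle$. We claim that
$$\mathbb E|\zeta|^3\lesssim t^{3(2k-2)}.\tag{14}$$

Let $L_v$ be the likelihood ratio against $2n$ observations from $p_{\mu_\alpha^0}$, and let $\bar L$ be its prior average. By (10) and (12), expectation under this reference law satisfies
$$\mathbb E_{\rm ref}L_vL_{v'}\le\exp\{Ca^2d\,(t^{2k-2}|\zeta|+\zeta^2)\}.$$
For $|\zeta|\ge t^{2k-2}$ and small $a$, this is at most $e^{d\zeta^2/8}$.

For independent uniform $v,v'$, we have $\mathbb P(|\zeta|>y)\le2e^{-dy^2/4}$. Integrating this tail gives $\mathbb E[e^{d\zeta^2/8};|\zeta|>y]\le4e^{-dy^2/8}$.

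The actual law of the data and $(v,v')$ has density $L_vL_{v'}/\bar L$ with respect to the reference law and two independent priors. Under it, $\mathbb P(\bar L\le x)\le x$. So for $y\ge t^{2k-2}$,
$$\mathbb P(|\zeta|>y)\le\inf_{x>0}\{x+4x^{-1}e^{-dy^2/8}\}=4e^{-dy^2/16}.$$
Since $t^{2k-2}\ge d^{-1/2}$, integration proves (14).

*Step 5 – Conclusion.* Apply Lemma 8 to $p_v^0=p_{\mu^v}$ and $p_v^1=p_{\mu'^v}$. Given the data, $v$ and $v'$ are independent posterior samples. Therefore, by (9), (13) and (14),
$$\begin{aligned}\mathbb E\big\|\mathbb E[g_v\mid X_1,\dots,X_{2n}]\big\|^2&=\sum_{\ell\ge0}\frac{\mathbb E\zeta^\ell}{\ell!}\|f^\ell\nu\|_\varphi^2\\&\lesssim a^2\big\{\varepsilon^2+\tau^2(t^{2k-2}t^{2k}+t^{4k-4}t^2+t^{6k-6})\big\}\lesssim a^2\varepsilon^2 .\end{aligned}$$
The last step uses $\varepsilon=\tau t^{2k-1}$ and $k\ge2$. For small $a$, the two $n$-sample mixtures are thus within total variation $1/2$.

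Projection on the first axis gives $W_r(\mu^v,\mu'^{v'})\ge W_r(\mu,\mu')$ for all $v,v'$. The method of two priors yields $\mathcal R_r^r\gtrsim B_r(\bar\varepsilon)$.

All hypotheses in Sections B.3 and B.5 have exactly $k$ atoms. This completes the proof of Theorem 4. ∎
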